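\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{The $(\alpha,\beta)$-superprocess is determined by its noise\\ if and only if its density has no zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\alpha\in(0,2)$ and $0<\beta<1\wedge\frac\alpha d$, the density of the $(\alpha,\beta)$-superprocess in $\R^d$ solves a fractional heat equation driven by spectrally positive $(1+\beta)$-stable white noise. We find exactly when the noise determines the process. If $\beta\le\frac{\alpha}{d+\alpha}$, the equation has a pathwise unique strong solution, and almost surely the density is positive at every point and at every time before extinction. This includes the critical value of $\beta$ and the parameters for which the density is unbounded on every open set. If $\beta>\frac{\alpha}{d+\alpha}$, there is no strong solution, and two copies of the process which are conditionally independent given the noise separate immediately with probability one.

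The proofs use neither duality nor the branching property. They give the same dichotomy for every noise coefficient $X^\gamma$ with $\frac1{1+\beta}\le\gamma<1$, with threshold $\gamma^*=\frac{\beta(d+\alpha)}{(1+\beta)\alpha}$. Below the threshold we also determine, up to constants, the probability that the density is positive at a given point.
\end{abstract}

\section{Introduction and statement of results}

Let $\Delta_\alpha=-(-\Delta)^{\alpha/2}$ on $\R^d$, with semigroup $S_t$ and transition density $p_t$. Let $\cM_F$ be the space of finite measures on $\R^d$ with the weak topology. The $(\alpha,\beta)$-superprocess is the $\cM_F$-valued Markov process satisfying $Ee^{-X_t(\phi)}=e^{-X_0(u_t)}$, where
\begin{equation}\label{pde}
\partial_tu=\Delta_\alpha u-u^{1+\beta},\qquad u_0=\phi\ge0.
\end{equation}
It has a density if and only if $\beta<\frac\alpha d$ \cite{F88}. The density solves
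\begin{equation}\label{spde}
\partial_tX_t(x)=\Delta_\alpha X_t(x)+X_{t-}(x)^\gamma\dot L(t,x)
\end{equation}
with $\gamma=\frac1{1+\beta}$, where $\dot L$ is a spectrally positive stable white noise of index $1+\beta$. We study two questions about \eqref{spde}: whether its solution has zeros, and whether it is a function of the noise. They turn out to be decided by the same condition.

\medskip\noindent\textbf{Assumption.} Throughout, $0<\alpha<2$, $0<\beta<1\wedge\frac\alpha d$ and $\frac1{1+\beta}\le\gamma<1$.\medskip

Let $\cN$ be a Poisson random measure on $\R_+\times\R^d\times(0,\infty)$ with intensity $ds\,dy\,\Pi(dz)$, where $\Pi(dz)=\frac{\beta(1+\beta)}{\Gamma(1-\beta)}z^{-2-\beta}dz$. The noise is $L(ds,dy)=\int z\,\tilde\cN(ds,dy,dz)$, where $\tilde\cN$ is the compensated measure. Filtrations satisfy the usual conditions, and $\cN$ is Poisson with respect to the filtration.

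\begin{definition}
A solution of \eqref{spde} is an adapted c\`adl\`ag $\cM_F$-valued process $X$ with the following properties. There is a predictable field $X_s(y)\ge0$ such that, a.s., $X_s(dy)=X_s(y)dy$ for a.e.\ $s$ and $\int_0^t\int X_s(y)^{\gamma(1+\beta)}dy\,ds<\infty$ for all $t$. For every $\phi\in C_b^2$,
\begin{equation}\label{weak}
X_t(\phi)=X_0(\phi)+\int_0^tX_s(\Delta_\alpha\phi)\,ds+\int_0^t\!\!\int\phi(y)X_s(y)^\gamma L(ds,dy).
\end{equation}
The solution is strong if it is a measurable function of $L$.
\end{definition}

Solutions exist for every $X_0\in\cM_F$ (Proposition~\ref{exist}). When $\gamma=\frac1{1+\beta}$, It\^o's formula for $e^{-X_s(u_{t-s})}$ shows that every solution has the law of the superprocess. We write $\zeta=\inf\{t:X_t=0\}$, and we fix the version of the density given by
\begin{equation}\label{version}
X_t(x)=\liminf_{s\uparrow t}S_{t-s}X_s(x).
\end{equation}
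At each fixed $(t,x)$ it agrees a.s.\ with the Green's function representation used in \cite{FMW}.

We first recall what is known about the zeros of the superprocess. Set $\beta^*=\frac\alpha{d+\alpha}$ and fix $t>0$.

\medskip\noindent\textbf{Theorem A.} [Evans, Perkins \cite{EP}; Li, Zhou \cite{LZ}] \emph{Almost surely on $\{X_t\ne0\}$, $\operatorname{supp}(X_t)=\R^d$.}

\medskip\noindent\textbf{Theorem B.} [Chen, V\'eron, Wang \cite{CVW}; Chen, V\'eron \cite{CV}; see \cite[Theorem 1.3]{H}] \emph{Fix $x\in\R^d$. If $\beta\le\beta^*$, then $X_t(x)>0$ a.s.\ on $\{X_t\ne0\}$. If $\beta>\beta^*$, then $P(X_t(x)=0)=\exp(-X_0*u^\infty_t(x))$, where $u^\infty$ is a very singular solution of \eqref{pde}. It satisfies}
\[
c\,t^{-1/\beta}p_1(t^{-1/\alpha}x)\le u^\infty_t(x)\le C\,t^{-1/\beta}p_1(t^{-1/\alpha}x)\log(e+t^{-1/\alpha}|x|).
\]

\noindent\textbf{Theorem C.} [Hughes \cite[Theorem 1.4]{H}] \emph{If $d=1$, $\alpha>1+\beta$ and $\beta<\beta^*$, then a.s.\ on $\{X_t\ne0\}$ the density $X_t(\cdot)$ is positive everywhere.}\medskip

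The proof of Theorem C relies on H\"older continuity of the density. Outside the range $d=1$, $\alpha>1+\beta$, the density is unbounded on every open set \cite{FMW}. The paper \cite{H} leaves open the case $\beta=\beta^*$ of Theorem C, and it asks for a probabilistic proof of the second half of Theorem B.

Pathwise uniqueness has been studied mostly for the Laplacian. For Gaussian white noise and a $\gamma$-H\"older coefficient, it holds when $\gamma>\frac34$ \cite{MP11} and when $\gamma=\frac34$ \cite{LXY}. For the coefficient $|X|^\gamma$ it fails among signed solutions when $\gamma<\frac34$ \cite{MMP}. Among non-negative solutions it was shown to fail for $\gamma\le\frac12$ in the presence of immigration \cite{BMP,Chen}, and Li and Sun \cite{LS} have just shown that it fails for super-Brownian motion. For stable noise, Mytnik \cite{M02} constructed weak solutions and left pathwise uniqueness open. Yang and Zhou \cite{YZ} proved it in dimension one for a range of parameters which includes super-Brownian motion with $1+\beta<\sqrt5-1$.

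Our main result gives a complete answer for superprocesses with stable motion and stable branching. In the statements below, $X_0\in\cM_F$ is deterministic and non-zero.

\begin{theorem}\label{main}
Let $\gamma=\frac1{1+\beta}$, so that $X$ is the $(\alpha,\beta)$-superprocess. The following are equivalent.

\noindent(i) $\beta\le\beta^*$.

\noindent(ii) Almost surely, $X_t(x)>0$ for all $t\in(0,\zeta)$ and all $x\in\R^d$.

\noindent(iii) Pathwise uniqueness holds for \eqref{spde}.

\noindent(iv) Equation \eqref{spde} has a strong solution.
\end{theorem}

By Theorem B, the noise therefore fails to determine the superprocess exactly when the limit $u^\infty$ of the fundamental solutions of \eqref{pde} is not flat. Theorem~\ref{main} is a special case of the next two results, which allow any $\gamma$. Define
\[
\gamma^*=\frac{\beta(d+\alpha)}{(1+\beta)\alpha}<1,\qquad\theta=\frac{\alpha-d\beta}{(1+\beta)(1-\gamma)}.
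\]
Then $\gamma\ge\gamma^*$ if and only if $\theta\ge\alpha$. For the superprocess this is the condition $\beta\le\beta^*$.

\begin{theorem}\label{above}
Let $\gamma\ge\gamma^*$, and let $X$ be a solution of \eqref{spde}.

\noindent(a) Almost surely, for every compact interval $I\subset(0,\zeta)$ and every ball $B$ there is $h>0$ such that $X_t(dx)\ge h\,dx$ on $B$ for all $t\in I$. In particular, $X_t(x)$ is bounded away from zero on compact subsets of $(0,\zeta)\times\R^d$.

\noindent(b) If $Y$ is a solution with the same noise and filtration, then for a.e.\ $(t,x)$,
\[
E(X_t(x)-Y_t(x))^+\le S_t(X_0-Y_0)^+(x).
\]
Hence the comparison principle and pathwise uniqueness hold, and every solution is strong.
\end{theorem}

\begin{theorem}\label{below}
Let $\gamma<\gamma^*$, and let $X$ be a solution of \eqref{spde}.

\noindent(a) For all $t>0$ and $x\in\R^d$, with constants depending only on $(\alpha,\beta,\gamma,d)$,
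\[
P(X_t(x)>0)\asymp1\wedge t^{-\theta/\alpha}S_tX_0(x).
\]
In particular, $\{x:X_t(x)>0\}$ has finite expected Lebesgue measure.

\noindent(b) For every $t>0$ and every measurable path-valued function $F$ of the noise,
\[
P\big(X_s=F(L)_s\text{ for all }s\le t\big)=0.
\]
Hence no solution is strong. Two copies of $X$ which are conditionally independent given $L$ are solutions with the same noise and initial value, and a.s.\ they differ on every interval $[0,t]$.
\end{theorem}

\begin{remark}\rm
Take $\gamma=\frac1{1+\beta}$ and $X_0=m\delta_0$ in Theorem~\ref{below}(a), and let $m\downarrow0$. This gives the probabilistic proof of Theorem B requested in \cite{H}, and it shows that the logarithm can be removed. Also, $\alpha-\theta$ is then the saturation dimension of \cite{H}.
\end{remark}

Even when the set of positivity has finite measure, it is dense at all times. Theorem A has no exceptional times:

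\begin{theorem}\label{support}
For every solution, almost surely $\operatorname{supp}(X_t)=\R^d$ for all $t\in(0,\zeta)$.
\end{theorem}

This contrasts with binary branching, for which Hong and Mytnik \cite{HM} found a dense set of times at which the support is compact. We do not treat $\alpha=2$, $\beta=1$ or $\gamma<\frac1{1+\beta}$. We note, however, that the formula for $\gamma^*$ returns the value $\frac34$ at $(\alpha,\beta,d)=(2,1,1)$.

The threshold comes from comparing two scales. In time $r^\alpha$, long jumps raise the density everywhere by about $r^\alpha$, while the noise can erase a bump of width $r$ and height $r^\theta$. If $\theta>\alpha$ the jumps win. At $\theta=\alpha$ they still win, because the mass deposited at each scale increases the jump rate at all smaller scales. The coefficient $X^\gamma$ is then locally Lipschitz along the solution. If $\theta<\alpha$, the jumps create isolated clusters in empty space. We show that the birth of such a cluster is destroyed by resampling an arbitrarily small fraction of the noise, and that a second solution which misses the birth does not catch up later.

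Several ideas come from earlier work. Long jumps are used as a source of mass, together with a Borel--Cantelli argument on a lattice, in \cite{H}. Controlling a downward excursion one level at a time goes back to Mueller \cite{Mu}. Our weights resemble the barriers of \cite{CVW}. Non-uniqueness is obtained by separating small clusters in \cite{BMP,MMP,Chen,LS}. Testing for strong solutions by slightly perturbing the noise is Tsirelson's method \cite{T}, which Warren \cite{W} applied to sticky Brownian motion. The main new ingredients are the lower tail bound in Lemma~\ref{drop}, which needs no continuity, the multiscale estimate in Lemma~\ref{boost}, and the functional $\Gamma$ of Lemma~\ref{growth}.

\medskip\noindent\textbf{Organization of the paper.} Section~\ref{s2} contains the basic estimates and the construction of solutions. Theorem~\ref{below}(a) is proved in Section~\ref{s3}, and Theorems~\ref{above}(a) and \ref{support} in Section~\ref{s4}. Sections~\ref{s5} and \ref{s6} contain the proofs of Theorems~\ref{above}(b) and \ref{below}(b).

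\section{Preliminaries}\label{s2}

We use the notation
\[
\kappa=\gamma(1+\beta)\in[1,1+\beta),\qquad\omega=1+\beta-\kappa,\qquad a=\frac{\theta+d}\alpha,\qquad b=d+\alpha.
\]
Thus $\theta\omega=\alpha-d\beta$ and $a\omega=1-d(\kappa-1)/\alpha$. We have $a>1$, because $a\omega-\omega$ is affine in $\kappa$ and is positive at $\kappa=1$ and at $\kappa=1+\beta$. If $X$ is a solution, then so is $r^{-\theta}X_{r^\alpha t}(rx)$, for a rescaled noise. Constants $c,C$ depend only on $(\alpha,\beta,\gamma,d)$ unless a subscript shows otherwise. We write $B_r=B(0,r)$ and $Q_T=(0,T)\times\R^d$.

\subsection{Transition densities and weights}

We use the standard estimates (see \cite{BJ})
\begin{equation}\label{heat}
p_t(x)\asymp t\,(t^{1/\alpha}+|x|)^{-b},\qquad|\nabla p_1(x)|\le C\frac{p_1(x)}{1+|x|}.
\end{equation}
The first gives $p_s(x)\wedge p_t(y)\le Cp_{s+t}(x+y)$, and hence
\begin{equation}\label{3P}
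p_s(x)p_t(y)\le C(s\wedge t)^{-d/\alpha}p_{s+t}(x+y).
\end{equation}
It also shows that $p\in L^q(Q_T)$ for $1\le q<1+\frac\alpha d$. The second estimate and scaling give, for $\eta\le\frac12$,
\begin{equation}\label{loglip}
p_{t'}(x'-y)\le(1+C\eta)p_t(x-y)\quad\text{if }|t-t'|\le\eta t,\ |x-x'|\le\eta t^{1/\alpha}.
\end{equation}

Fix a smooth concave function $f$ on $[0,\infty)$ with $f(u)=u$ for $u\le\frac12$ and $f(u)=1$ for $u\ge2$. Then $\frac12(1\wedge u)\le f(u)\le1\wedge u$. Define
\[
\Phi_m(y)=f(m|y|^{-b}),\qquad w_r=r^{-b}\Phi_{r^b}.
\]
The function $w_r$ is non-increasing in $r$, and it equals $|y|^{-b}$ outside $B_{2r}$. Moreover,
\begin{equation}\label{w}
\tfrac12(r\vee|y|)^{-b}\le w_r(y)\le(r\vee|y|)^{-b},\qquad|\partial_rw_r|\le Cr^{-b-1}1_{B_{2r}},\qquad|\Delta_\alpha w_r|\le Cr^{-\alpha}w_r.
\end{equation}
The last bound holds by scaling, since $w_1$ and its second derivatives are $O((1+|y|)^{-b})$. By \eqref{heat}, $S_uw_r\asymp w_r$ for $u\le r^\alpha$.

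\subsection{Stochastic integrals}

For predictable $g$, we call $A_t=\int_0^t\int|g|^{1+\beta}dy\,ds$ the \emph{clock} of $M_t=\int_0^t\int g\,dL$. For $u>0$,
\begin{equation}\label{weaktype}
P\Big(\sup_{s\le t}|M_s|\ge u\Big)\le Cu^{-1-\beta}EA_t.
\end{equation}
To see this, separate the atoms with $z|g|>u$. Their expected number is $Cu^{-1-\beta}EA_t$, and their compensator has mean at most $Cu^{-\beta}EA_t$. The remaining martingale has variance $Cu^{1-\beta}EA_t$.

In particular, $E\sup_{s\le t}|M_s|^q\le C_q(EA_t)^{q/(1+\beta)}$ for $q<1+\beta$. If $N=N_0+M$ is non-negative, we also have $P(N_t>u)\le N_0/u$. Integrating the smaller of the two tail bounds gives
\begin{equation}\label{interp}
EN_t^q\le C_q\big(N_0^q+N_0^{1-\vartheta}(EA_t)^\vartheta\big),\qquad1\le q<1+\beta,\quad\vartheta=\frac{q-1}\beta.
\end{equation}

The \emph{drift} of a semimartingale is the time derivative of its predictable finite variation part. Suppose that $g\ge0$ and $dN=v\,ds+dM$. Then $N$ has no negative jumps, and by It\^o's formula $F(N)$ has drift
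\[
F'(N)v+\dot A\,\cG F(N),\qquad\cG F(u)=\int\big(F(u+z)-F(u)-zF'(u)\big)\Pi(dz).
\]
For $0<q<1+\beta$ we have $\cG u^q=c_qu^{q-1-\beta}$, where $c_q$ is continuous in $q$ and has the sign of $q-1$.

\subsection{Two estimates for the density}

Equation \eqref{weak} extends in the usual way to time-dependent test functions. Fix $t>0$. Let $\phi$ be either a Borel function with $0\le\phi\le1$, or the measure $t^{d/\alpha}\delta_x$. Then
\[
N_s=X_s(S_{t-s}\phi),\qquad s<t,
\]
is a non-negative local martingale with clock $A_s=\int_0^s\int(S_{t-r}\phi)^{1+\beta}X_r^\kappa\,dy\,dr$.

\begin{lemma}\label{clock}
Let $H=t^a$. For every stopping time $\tau$, on $\{\tau<t\}$,
\[
E(A_t-A_\tau\,|\,\cF_\tau)\le CH^\omega N_\tau(N_\tau+H)^{\kappa-1}.
\]
\end{lemma}

\begin{proof}
By scaling, let $t=1$. We treat $\tau=0$. The same computation, with the same constants, applies conditionally from any deterministic time. The general case then follows by discretizing $\tau$ and using right continuity of $N$ and Fatou's lemma.

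Let $g_s=S_{1-s}\phi\le C(1-s)^{-d/\alpha}$ and $k(r,s)=(s-r)\wedge(1-s)$. By \eqref{3P},
\begin{equation}\label{g3P}
g_s(y)p_{s-r}(y-z)\le Ck(r,s)^{-d/\alpha}g_r(z).
\end{equation}
Let $\tau_n$ be the minimum of $1-\frac1n$ and the time at which $\int_0^s\int X^\kappa$ reaches $n$. Set
\[
u(s,y)=E(X_s(y)^\kappa;s<\tau_n),\qquad v(s,y)=S_sX_0(y),
\]
and let $\mathcal Pu(s,y)=\int_0^s\int p_{s-r}(y-z)^{1+\beta}u(r,z)\,dz\,dr$. Both $u$ and $\mathcal Pu$ are integrable on $Q_1$. By the stochastic Fubini theorem, for a.e.\ $(s,y)$, $X_s(y)$ agrees on $\{s<\tau_n\}$ with the terminal value of the non-negative martingale $r\mapsto S_{s-r}X_r(y)$ stopped at $\tau_n$. This martingale has expected clock $\mathcal Pu(s,y)$. Hence \eqref{interp} and Young's inequality give, for any $\epsilon>0$,
\[
u\le C_\epsilon(v^\kappa+v)+\epsilon\mathcal Pu\quad\text{a.e.}
\]

We multiply by $g^{1+\beta}$ and integrate over $Q_1$. The integral of $g^{1+\beta}u$ is finite, since $u$ vanishes for $s>1-\frac1n$. By \eqref{g3P} and the semigroup property,
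\[
\int_r^1\!\!\int\big(g_s(y)p_{s-r}(y-z)\big)^{1+\beta}dy\,ds\le Cg_r(z)^{1+\beta}\int_r^1k(r,s)^{-d\beta/\alpha}ds\le Cg_r(z)^{1+\beta}.
\]
So for small $\epsilon$ the term $\epsilon\mathcal Pu$ can be absorbed on the left. Next, $\int g_sv\,dy=N_0$, and $g_sv\le Ck(0,s)^{-d/\alpha}N_0$ by \eqref{g3P}. Therefore
\[
\int g_s^{1+\beta}(v^\kappa+v)\,dy\le Ck(0,s)^{-d\beta/\alpha}(N_0^\kappa+N_0).
\]
This is integrable in $s$. Letting $n\to\infty$ gives $EA_1\le C(N_0^\kappa+N_0)$.
\end{proof}

It follows that $N$ is a martingale with integrable supremum. We denote its limit by $N_t$. By \eqref{interp},
\begin{equation}\label{moment}
EN_t^q\le C_qN_0(N_0+H)^{q-1},\qquad1\le q<1+\beta.
\end{equation}
When $\phi$ is a function, $N_t=X_t(\phi)$ a.s. When $\phi=t^{d/\alpha}\delta_x$, we obtain that for fixed $(t,x)$, a.s.,
\begin{equation}\label{mild}
X_t(x)=S_tX_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)X_s(y)^\gamma L(ds,dy).
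\end{equation}
For fixed $t$, this is a.s.\ a density of $X_t$. With $h=t^{\theta/\alpha}$, the expected clock in \eqref{mild} is at most
\begin{equation}\label{ptclock}
Ch^\omega(S_tX_0(x)+h)^\kappa.
\end{equation}

Taking $\phi=1$ shows that the total mass is a martingale with integrable supremum on bounded time intervals. This justifies taking expectations in It\^o's formula below. It also shows that $X_t=0$ for $t\ge\zeta$, and that $X_{t-}\ne0$ for $0<t<\zeta$. Consequently,
\begin{equation}\label{alive}
\inf_{s\le t}X_s(w_1)>0\quad\text{for all }t<\zeta.
\end{equation}

The next lemma says that a mass much larger than $t^a$ is very unlikely to lose a given fraction of itself in time $t$.

\begin{lemma}\label{drop}
Let $0\le\phi\le1$, $0\le s_0<t$, $K\ge1$ and $0<\eta<1$. On the event $\{N_{s_0}\ge K(t-s_0)^a\}$,
\[
P\big(N_s\le(1-\eta)N_{s_0}\text{ for some }s\in[s_0,t)\,\big|\,\cF_{s_0}\big)\le\exp(1-c\eta K^{1-\gamma}).
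\]
\end{lemma}

\begin{proof}
We may take $s_0=0$. For $k\in\N$, let $\tau_i$ be the first time that $N\le(1-i\eta/k)N_0$. Since $N$ has no negative jumps, it equals this level at $\tau_i$. By \eqref{weaktype} and Lemma~\ref{clock}, on $\{\tau_i<t\}$,
\[
P(\tau_{i+1}<t\,|\,\cF_{\tau_i})\le C\Big(\frac k{\eta N_0}\Big)^{1+\beta}H^\omega N_0^\kappa\le C\Big(\frac k{\eta K^{1-\gamma}}\Big)^{1+\beta}.
\]
For $k=\lfloor c\eta K^{1-\gamma}\rfloor$ with $c$ small, this is at most $e^{-1}$. Hence $P(\tau_k<t)\le e^{-k}$. If $k=0$ the claim is trivial.
\end{proof}

\subsection{Existence of solutions}

\begin{proposition}\label{exist}
For every $X_0\in\cM_F$, equation \eqref{spde} has a solution on some probability space.
\end{proposition}

\begin{proof}
We use compactness, as in \cite{M02}. Let $L^n$ be the compensated noise made of the atoms with $|y|\le n$ and $z>1/n$, and let $\sigma_n(u)=nu\wedge u^\gamma$. We construct a non-negative solution $X^n$ of the equation with noise term $\sigma_n(X^n)\dot L^n$ by interlacing. Between atoms it solves $\partial_tu=\Delta_\alpha u-C_n1_{B_n}\sigma_n(u)$, which has a Lipschitz absorption term. At an atom $(s,y,z)$ we add $z\sigma_n(X^n_{s-}(y))\delta_y$.

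The proofs of \eqref{weaktype} and Lemma~\ref{clock} apply with constants independent of $n$. Taking $\phi=1$ gives
\begin{equation}\label{unif}
\sup_nE\int_{Q_T}(X^n)^\kappa<\infty,\qquad EX^n_t(1)=X_0(1).
\end{equation}
Let $Z^n=X^n-SX_0$ be the stochastic convolution, and let $\rho_\epsilon$ be a space-time mollifier. We extend $p$ and $Z^n$ by zero to negative times. By \eqref{weaktype}, Jensen's inequality and \eqref{unif}, for bounded $\cK\subset Q_T$,
\[
E\|Z^n*\rho_\epsilon-Z^n\|^\kappa_{L^\kappa(\cK)}\le C_{\cK,T,X_0}\|p*\rho_\epsilon-p\|^\kappa_{L^{1+\beta}((-1,T)\times\R^d)}.
\]
The right side tends to $0$ with $\epsilon$, so $(X^n)$ is tight in $L^\kappa_{\rm loc}([0,\infty)\times\R^d)$.

By Skorokhod's theorem, along a subsequence and on a new space, $X^n$ and its Poisson measure converge a.s.\ to some $(X,\cN)$. The future of $\cN$ remains independent of the past of $(X,\cN)$. Also $\sigma_n(X^n)\to X^\gamma$ in $L^{1+\beta}_{\rm loc}$.

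Let $\phi\in C_c^\infty$. Approximate $\phi\,\sigma_n(X^n)$ by its averages over the cells of a fine space-time grid, delayed by one time step. By the $L^{1+\beta}$ convergence and \eqref{weaktype}, the error in the stochastic integral is small in probability, uniformly in $n$. The integrals of the step functions converge. Hence the stochastic integrals converge. The drift terms converge by \eqref{unif}, because $\Delta_\alpha\phi$ vanishes at infinity. So \eqref{weak} holds for a.e.\ $t$, and its right side defines a vaguely c\`adl\`ag version of $X$.

Finally, take cutoffs $\phi_R\uparrow1$ with $\|\Delta_\alpha\phi_R\|_\infty\to0$. By Fatou's lemma in \eqref{unif} and by \eqref{weaktype}, $X_t(\phi_R)$ converges locally uniformly in $t$, in probability. Thus $X$ is c\`adl\`ag in $\cM_F$, and \eqref{weak} extends to $C_b^2$.
\end{proof}

\section{The density at a fixed point}\label{s3}

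In this section $\gamma<\gamma^*$, that is, $\theta<\alpha$. Let
\[
\chi=b\omega+d(\kappa-1)=\alpha\omega+d\beta>\alpha.
\]
We fix $\lambda\in(\frac1\chi,\frac1\alpha)$ so close to $\frac1\alpha$ that
\begin{equation}\label{delta}
\delta:=a-\lambda d-\tfrac2\beta(1-\lambda\alpha)>0.
\end{equation}
This is possible because $\delta\to\theta/\alpha$ as $\lambda\to1/\alpha$. From $\lambda\chi>1$ we get $\lambda b\omega>1-\lambda d(\kappa-1)\ge a\omega$, so $\lambda b>a>d/\alpha$.

By \eqref{w} and H\"older's inequality, the clock of $X_s(w_r)$ grows at rate
\begin{equation}\label{rate}
\int w_r^{1+\beta}X_s^\kappa\,dy\ge c\,r^{-\chi}\big(r^{-b}X_s(B_{2r})\big)^\kappa.
\end{equation}
We use this to show that, with high probability, little mass enters a shrinking neighbourhood of a point which starts far from the mass.

\begin{proposition}\label{quiet}
Let $t\le1$, $x\in\R^d$ and $J_s=X_s(w_{(t-s)^\lambda}(\cdot-x))$. For $0<\eta\le1$,
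\[
P\Big(\sup_{s<t}J_s>\eta\Big)\le CJ_0/\eta.
\]
\end{proposition}

\begin{proof}
Take $x=0$. Write $\tau=t-s$, $r=\tau^\lambda$ and $n=r^{-b}X_s(B_{2r})$. Then $n\le CJ$. By \eqref{w}, the drift of $J$ is at most $C(r^{-\alpha}J+\tau^{-1}n)$.

Let $F(u)=\int_0^u(1+v^\omega)^{-1}dv$. It is increasing and concave, and $u/2\le F(u)\le u$ on $[0,1]$. We have $F''(v)\le-cv^{\omega-1}$ on $(0,2]$. Keeping only $z\le u$ in the integral defining $\cG F$, we get
\[
\cG F(u)\le-cu^{\omega-\beta}=-cu^{1-\kappa},\qquad0<u\le1.
\]
Put $\xi=n/J\le C$ and $\epsilon=\lambda\chi-1>0$. While $0<J\le1$, \eqref{rate} shows that the drift of $F(J)$ is at most
\[
J\big[C\tau^{-\lambda\alpha}+\tau^{-1}(C\xi-c\tau^{-\epsilon}\xi^\kappa)\big]\le CF(J)\big[\tau^{-\lambda\alpha}+\tau^{-1+\epsilon/\kappa}\big].
\]
For small $\tau$ the inequality follows from $\xi\le\tau^{\epsilon/\kappa}+\tau^{\epsilon/\kappa-\epsilon}\xi^\kappa$. For the other $\tau$ it follows from $\xi\le C$.

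The last bracket is integrable over $(0,1)$, and $J$ is absorbed at $0$. So $F(J)$, stopped when $J$ exceeds $\eta$, becomes a supermartingale after multiplication by a deterministic factor with values in $[c,1]$. The maximal inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{below}(a)]
By scaling, let $t=1$. By \eqref{heat} and \eqref{w},
\[
p_\tau\le C(\tau+\tau^{\lambda b-d/\alpha})\,w_{\tau^\lambda},
\]
and the prefactor tends to $0$ with $\tau$. Hence $X_1(x)=0$ on $\{\sup_{s<1}J_s\le1\}$. Since $J_0\le CS_1X_0(x)$, Proposition~\ref{quiet} gives the upper bound.

For the lower bound, let $v=S_1X_0(x)=EX_1(x)$ and $1<q<1+\beta$. By H\"older's inequality and \eqref{moment},
\[
P(X_1(x)>0)\ge\frac{v^{q/(q-1)}}{(EX_1(x)^q)^{1/(q-1)}}\ge\frac{cv}{1+v}.\qedhere
\]
\end{proof}

\section{Strict positivity of the density}\label{s4}

Until the last proof of this section, $\gamma\ge\gamma^*$. Then $(r^\alpha)^a\le r^b$ for $r\le1$. Let $r_n=2^{-n}$ and
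\[
J_n(s,x)=X_s(w_{r_n}(\cdot-x)).
\]
Up to a constant, this is the rate per unit volume at which jumps longer than $r_n$ bring mass to $x$. It is non-decreasing in $n$. At $\gamma=\gamma^*$, a single scale gives no estimate strong enough for a union bound over space and time. The next lemma collects the contributions of $n$ scales.

\begin{lemma}\label{boost}
For each $I_0>0$ there are $k\in\N$ and $c_1>0$ such that, for all $I\ge I_0$, $n\ge1$, $x\in\R^d$ and $t\ge r_n^\alpha$,
\[
P\Big(\inf_{t-r_n^\alpha\le s\le t}J_n(s,x)\ge I,\ \inf_{t-r_{2n+k}^\alpha\le s<t}J_{2n}(s,x)<c_1nI\Big)\le2^{-(2b+1)n}.
\]
\end{lemma}

\begin{proof}
Take $x=0$. For $n<j\le2n$, let $D_j=B_{r_j}\setminus B_{r_{j+1}}$ and $N^j_s=X_s(S_{t-s}1_{D_j})$. Let $s_m=t-r_m^\alpha$ for $n+k<m\le2n+k$, and let $s_{2n+k+1}=t$. We call $[s_m,s_{m+1}]\cap[0,t)$ the window $m$. There are $n$ windows.

By \eqref{heat}, $S_u1_{D_j}\ge cur_j^dw_{r_j}$ for $u\le r_j^\alpha$. So if $J_n\ge I$ on $[t-r_n^\alpha,t]$, then
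\begin{equation}\label{start}
N^j_{s_{j+k}}\ge\nu_j:=cIr_{j+k}^\alpha r_j^d.
\end{equation}
Let $\eta_i=(i+2)^{-2}$, so that $\prod_{i\ge0}(1-\eta_i)=\frac12$. For $i\ge0$, say that scale $j$ \emph{fails} in the window $m=j+k+i$ if $N^j_{s_m}\ge\nu_j/2$ and $N^j$ falls to $(1-\eta_i)N^j_{s_m}$ during that window. We have $\nu_j/r_m^b=cI2^{kd+ib}$. By Lemma~\ref{drop}, for large $k$ this failure has conditional probability, given $\cF_{s_m}$, at most
\[
\pi_i=\exp\big(1-c\eta_i(I_02^{kd+ib})^{1-\gamma}\big).
\]

Let $\xi_m$ be the number of scales which fail in window $m$. If $\xi_m>0$, then $\xi_m\le i+1$, where $i$ is the largest index among the failures. With $\Lambda=2^{4b+4}$ and $k$ large, it follows that
\[
E(\Lambda^{\xi_m}\,|\,\cF_{s_m})\le1+\sum_{i\ge0}\Lambda^{i+1}\pi_i\le2.
\]
Hence $P(\sum_m\xi_m\ge n/2)\le2^n\Lambda^{-n/2}=2^{-(2b+1)n}$.

Off this event, at least $n/2$ scales never fail. If \eqref{start} holds, each of them satisfies $N^j_s\ge\nu_j/2$ throughout the last window. Now $\sum_jr_j^{-b}1_{D_j}\le2w_{r_{2n}}$, and $S_{t-s}w_{r_{2n}}\le Cw_{r_{2n}}$ in that window. Therefore
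\[
J_{2n}(s,0)\ge c\sum_jr_j^{-b}N^j_s\ge c\,2^{-k\alpha}nI.\qedhere
\]
\end{proof}

\begin{proposition}\label{poly}
Almost surely, for every $Q\ge0$ and every compact $\cK\subset(0,\zeta)\times\R^d$, we have $\inf_\cK J_n\ge n^Q$ for all large $n$.
\end{proposition}

\begin{proof}
We show by induction on the integer $Q$ that, a.s., $\liminf_nn^{-Q}\inf_\cK J_n>0$ for all $\cK$. This is enough, since $Q$ is arbitrary. The case $Q=0$ follows from \eqref{alive}.

Fix a rational $I_0>0$. Apply Lemma~\ref{boost} with $I=I_0n^Q$ at the points of $r_{2n+k}^\alpha\N\times r_{2n}\Z^d$ in a bounded region. There are $O(2^{2bn})$ of these. By the Borel--Cantelli lemma, for large $n$ none of the exceptional events occurs.

Suppose that $J_n\ge I_0n^Q$ on a neighbourhood of $\cK$ for all large $n$. Moving $x$ by $O(r_{2n})$ changes $J_{2n}(s,x)$ by a bounded factor. Hence $J_{2n+1}\ge J_{2n}\ge c_{I_0}n^{Q+1}$ on $\cK$ for all large $n$.
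\end{proof}

\begin{proof}[Proof of Theorem~\ref{above}(a)]
Let $\tau_n=r_n^\alpha$, $u_n=\tau_n-\tau_{n+1}$ and $V_n(s,x)=S_{\tau_n}X_s(x)$. By \eqref{heat}, $V_n\ge c\tau_nJ_n$.

For $(t,x')$ in the grid $n^{-2}u_n\N\times n^{-2}r_n\Z^d$, consider the martingale
\[
N_s=S_{\tau_{n+1}+t-s}X_s(x')/p_{\tau_{n+1}}(0),\qquad t-u_n\le s<t.
\]
It corresponds to $\phi=p_{\tau_{n+1}}(\cdot-x')/p_{\tau_{n+1}}(0)\le1$. Its initial value is at least $cr_n^bJ_n(t-u_n,x')$. Choose $Q$ with $Q(1-\gamma)\ge4$. By Lemma~\ref{drop}, the probability that $J_n(t-u_n,x')\ge n^Q$ and $N$ falls by the fraction $n^{-2}$ is at most $e^{1-cn^2}$ for large $n$. A bounded region contains $O(2^{Cn})$ grid points.

By the Borel--Cantelli lemma and Proposition~\ref{poly}, a.s.\ the following holds for each compact subset of $(0,\zeta)\times\R^d$ and all large $n$. At every grid point $(t,x')$ of that set,
\begin{equation}\label{step}
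S_{\tau_{n+1}+t-s}X_s(x')\ge(1-n^{-2})V_n(t-u_n,x'),\qquad t-u_n\le s<t.
\end{equation}

Fix a compact $\cK\subset(0,\zeta)\times\R^d$. Let $\cK_n$ be its closed neighbourhood of radius $\sum_{j\ge n}(\tau_j+d\,r_j)$, and let $v_n=\inf_{\cK_n}V_n$. For large $n$ we have $\cK_n\subset(0,\zeta)\times\R^d$ and $v_n>0$. Given $(s,x)\in\cK_{n+1}$, choose a grid point with $0<t-s\le n^{-2}u_n$ and $|x-x'|\le d\,n^{-2}r_n$. Then $(t-u_n,x')\in\cK_n$. By \eqref{loglip} and \eqref{step}, $V_{n+1}(s,x)\ge(1-Cn^{-2})v_n$. Thus $v_{n+1}\ge(1-Cn^{-2})v_n$ for large $n$, and $h=\liminf_nv_n>0$.

For each $s$, the measures $V_n(s,x)dx$ converge weakly to $X_s$. Taking $\cK=I\times\bar B$ with $B$ open, we obtain $X_s\ge h\,dx$ on $B$ for all $s\in I$. The last assertion follows from \eqref{version}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{support}]
Here $\gamma$ is arbitrary. Fix a ball $B$, and let $B'$ be the concentric ball of half the radius. For $t\in4^{-n}\N$, let $N_s=X_s(S_{t-s}1_{B'})$ on $[t-2^{-n},t)$. Its initial value is at least $c_B2^{-n}X_{t-2^{-n}}(w_1)$. By \eqref{alive}, this exceeds $2^{-n}/n$ for large $n$, uniformly for $t$ in a compact subset of $(0,\zeta)$.

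Since $a>1$, we may apply Lemma~\ref{drop} with $K=2^{n(a-1)}/n$ and $\eta=\frac12$, and then the Borel--Cantelli lemma. We find that a.s., for every $s\in(0,\zeta)$ and all large $n$, there is $u\le4^{-n}$ with $X_s(S_u1_{B'})\ge2^{-n}/(2n)$. As $S_u1_{B'}\le1_B+C_Bu$, this forces $X_s(B)>0$. It remains to let $B$ run through a countable base.
\end{proof}

\section{Pathwise uniqueness when $\gamma\ge\gamma^*$}\label{s5}

By Theorem~\ref{above}(a), the difference of two solutions satisfies a linear equation with a locally bounded coefficient. That coefficient may be large near spatial infinity and near $t=0$. We therefore need an estimate which does not depend on its size. Fix
\[
q\in\big(1+\beta,\ 2\wedge(1+\tfrac\alpha d)\big).
\]

\begin{lemma}\label{Lq}
Let $g$ be predictable with $\int_{Q_T}|g|^{1+\beta}<\infty$ a.s., and let $0\le k_t(x,y)\le p_t(x-y)$. Then $\int_0^t\int k_{t-s}(x,y)g(s,y)L(ds,dy)$ belongs a.s.\ to $L^q(Q_T)$.
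\end{lemma}

\begin{proof}
By stopping, we may assume that $E\int|g|^{1+\beta}<\infty$. Consider first the atoms with $z|g|\le1$. By the Burkholder--Davis--Gundy inequality and $q\le2$, their compensated contribution has $q$-th moment at most $CE\int\!\int p_{t-s}(x-y)^q|g|^{1+\beta}$. This is integrable in $(t,x)$. There are finitely many other atoms, and each contributes at most a multiple of a translate of $p\in L^q$. Their compensator is bounded by $Cp*|g|^{1+\beta}\in L^q$.
\end{proof}

Let $B$ be an open ball, and let $\xi$ be the $\alpha$-stable process, with expectation $E^\xi_x$ and exit time $\tau_B$. Denote the killed kernel and semigroup by $p^B$ and $S^B$. For an $\cF_0$-measurable function $\mu$ and a predictable function $h$ on $B$, set
\[
P[\mu,h]_t=S^B_t\mu+\int_0^tS^B_{t-s}h_s\,ds.
\]

\begin{lemma}\label{kato}
Let $\tau$ be a stopping time, and let $V$ be predictable, bounded and non-negative. Suppose that $Z$ is predictable, that $Z$ and $P[|\mu|,|h|]$ belong a.s.\ to $L^q((0,T)\times B)$, and that a.e.\ on $\{t<\tau\}$,
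\[
Z_t(x)=P[\mu,h]_t(x)+\int_0^t\!\!\int_Bp^B_{t-s}(x,y)V_s(y)Z_s(y)L(ds,dy).
\]
Then $E(Z_t(x)^+;t<\tau)\le EP[\mu^+,h^+]_t(x)$ for a.e.\ $(t,x)\in(0,T)\times B$.
\end{lemma}

\begin{proof}
By monotone convergence, we may decrease $\tau$ and assume two things. First, $Z$ and $P[|\mu|,|h|]$, multiplied by $1_{t\le\tau}$, lie in the space $\mathbb L$ of predictable elements of $L^q(\Omega\times(0,T)\times B)$. Second, for some $K$ there is no atom with $y\in B$ and $z>K$ before $\tau$.

We may then replace $L$ by the noise $\hat L$ consisting of the compensated atoms with $z\le K$ and the drift $-\int_K^\infty z\Pi(dz)\,ds\,dy$. For integrands on $(0,T)\times B$, the Burkholder--Davis--Gundy and H\"older inequalities give
\[
E\Big|\int g\,d\hat L\Big|^q\le C_{K,T,B}\,E\int|g|^q.
\]
Let $\rho_\epsilon\ge0$ be a spatial mollifier, with $\rho_0=\delta_0$. Define
\[
\cT_\epsilon U(t,x)=1_{t\le\tau}\int_0^t\!\!\int_B\Big(\int_Bp^B_{t-s}(x,x')U_s(x')\rho_\epsilon(x'-y)\,dx'\Big)V_s(y)\hat L(ds,dy).
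\]
Give $\mathbb L$ the weight $e^{-\Lambda t}$. By Jensen's inequality, $\|\cT_\epsilon\|^q$ is bounded by a constant, independent of $\epsilon$ and $\Lambda$, times $\int_0^Te^{-\Lambda t}t^{-d(q-1)/\alpha}dt$. So $\|\cT_\epsilon\|\le\frac12$ for large $\Lambda$. Mollification converges in $L^q(dy)$, and hence $\cT_\epsilon\to\cT_0$ strongly by dominated convergence. It follows that $(1-\cT_\epsilon)^{-1}\to(1-\cT_0)^{-1}$ strongly.

Suppose that $\mu,h\ge0$ are bounded and that $\epsilon>0$. For a fixed path $\xi$ and fixed $t$, let $\cE_{s,r}$, $s\le r\le t$, be the stochastic exponential of
\[
r\mapsto\int_s^r\!\!\int_B\rho_\epsilon(\xi_{t-r'}-y)V_{r'}(y)\hat L(dr',dy).
\]
This process has bounded positive jumps and a bounded non-positive drift. Thus $\cE_{s,t}\ge0$, $E(\cE_{s,t}|\cF_s)\le1$, and the $q$-th moments of $\cE_{s,t}$ are bounded. Set
\[
U(t,x)=1_{t\le\tau}E^\xi_x\Big(\mu(\xi_t)\cE_{0,t}1_{t<\tau_B}+\int_0^{t\wedge\tau_B}h_{t-u}(\xi_u)\cE_{t-u,t}\,du\Big).
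\]
Substitute the linear equation for $\cE$, and use the stochastic Fubini theorem and the Markov property of $\xi$ at time $t-r$. This gives $U=1_{t\le\tau}P[\mu,h]+\cT_\epsilon U$. Clearly $U\in\mathbb L$, $U\ge0$ and $EU\le EP[\mu,h]$.

We now let $\epsilon\to0$ and then remove the bound on the data by truncation. This shows that
\[
U^\pm=(1-\cT_0)^{-1}\big(1_{t\le\tau}P[\mu^\pm,h^\pm]\big)
\]
are non-negative and satisfy $EU^\pm\le EP[\mu^\pm,h^\pm]$. Since $1_{t\le\tau}Z=U^+-U^-$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{above}(b)]
Fix $t_0>0$ and a ball $B$. Restart \eqref{mild} at time $t_0$, and insert the identity
\[
p_t(x-y)=p^B_t(x,y)+E^\xi_x\big(p_{t-\tau_B}(\xi_{\tau_B}-y);\tau_B<t\big).
\]
The stochastic Fubini theorem applies by \eqref{ptclock}. For $x\in B$ it gives
\[
X_t(x)=S^B_{t-t_0}X_{t_0}(x)+E^\xi_x\big(X_{t-\tau_B}(\xi_{\tau_B});\tau_B<t-t_0\big)+\int_{t_0}^t\!\!\int_Bp^B_{t-s}(x,y)X_s(y)^\gamma L(ds,dy).
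\]
The stable process leaves a ball by a jump. By the Ikeda--Watanabe formula \cite{IW}, the middle term equals $\int_{t_0}^tS^B_{t-s}h^X_s\,ds$, where
\[
h^X_s(y)=c_{d,\alpha}\int_{B^c}|y-z|^{-b}X_s(z)\,dz
\]
and $c_{d,\alpha}|z|^{-b}$ is the L\'evy density. By Lemma~\ref{Lq}, both $X$ and the last term are a.s.\ in $L^q$ on bounded time intervals. Hence so is the sum of the first two terms. The same statements hold for $Y$.

Let $Z=X-Y$ and $V=1_{X\ne Y}(X^\gamma-Y^\gamma)/(X-Y)$. By concavity, $0\le V\le X^{\gamma-1}$. Let $\tau_k$ be the first time $s\ge t_0$ at which the inequality $X_s\ge k^{-1}dx$ fails on $B$. Then $V\le k^{1-\gamma}$ a.e.\ on $(t_0,\tau_k)\times B$.

Apply Lemma~\ref{kato} from time $t_0$, with $\mu=Z_{t_0}$ and $h=h^X-h^Y$, and let $k\to\infty$. By part (a), on $\{t_0<t<\zeta\}$ we have $t<\tau_k$ for large $k$. On $\{t\ge\zeta\}$ we have $Z_t^+=0$. Using $h^+\le h^X$, we obtain for a.e.\ $t>t_0$ and $x\in B$,
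\[
EZ_t(x)^+\le S_{t-t_0}(EZ_{t_0}^+)(x)+E^\xi_x\big(S_{t-\tau_B}X_0(\xi_{\tau_B});\tau_B<t-t_0\big).
\]
The last term is at most $Ct_0^{-d/\alpha}X_0(1)P^\xi_x(\tau_B<t)$, which vanishes as $B\uparrow\R^d$.

It remains to let $t_0\downarrow0$. By \eqref{weaktype}, \eqref{ptclock} and Young's inequality, for any $\epsilon>0$,
\[
E|X_{t_0}(y)-S_{t_0}X_0(y)|\le\epsilon S_{t_0}X_0(y)+C_\epsilon t_0^{\theta/\alpha},
\]
and likewise for $Y$. Hence
\[
EZ_t(x)^+\le S_t(X_0-Y_0)^+(x)+\epsilon S_t(X_0+Y_0)(x)+C_\epsilon t_0^{\theta/\alpha}.
\]
Let $t_0\downarrow0$ and then $\epsilon\downarrow0$ to get the stated bound. If $X_0\le Y_0$, right continuity now gives $X_t\le Y_t$ for all $t$, a.s. This proves pathwise uniqueness, and every solution is strong by the Yamada--Watanabe theorem \cite{K}.
\end{proof}

\section{Separation of solutions when $\gamma<\gamma^*$}\label{s6}

We keep the constants $\chi,\lambda,\delta$ of Section~\ref{s3}.

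\subsection{Resampling the noise}

For $0<\epsilon\le1$, let $\cN^0,\cN^1,\cN^2$ be independent Poisson measures whose intensities are $1-\epsilon$, $\epsilon$ and $\epsilon$ times that of $\cN$. Let $L$ and $L'$ be the noises built from $\cN^0+\cN^1$ and $\cN^0+\cN^2$. An \emph{$\epsilon$-pair} is a pair $(X,Y)$ of solutions driven by $L$ and $L'$, in a filtration for which the three measures are jointly Poisson. We write $U=X+Y$.

The point of the next result is that its bound is uniform in $\epsilon$.

\begin{proposition}\label{sep}
There is $\eta_0\in(0,1)$ with the following property. For each $I>0$ there are $c_I,T_I>0$ such that, if $T\le T_I$ and $R=T^\lambda$, then every $\epsilon$-pair with $X_0(w_1)\ge I$ and $U_0(w_R)\le\eta_0$ satisfies
\[
P\big(X_{3T}(B_{2R})-Y_{3T}(B_{2R})\ge R^b\big)\ge c_IT^{1-\delta}.
\]
\end{proposition}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{below}(b)]
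Suppose that $X=F(L)$ on $[0,t]$ with probability at least $p_0>0$. This remains true when $t$ is decreased. Let $\varrho=p_0^2/6$. Since $\zeta>0$ a.s., we may assume that $t\le\frac12$ and $P(\zeta\le t)\le\varrho$.

Construct an $\epsilon$-pair as follows. Given the three Poisson measures, draw $X$ and $Y$ independently from the conditional law of the solution given its noise, evaluated at $L$ and at $L'$. As in the Yamada--Watanabe construction \cite{K}, both are solutions in the joint filtration.

For small $T$, divide $[t/2,t]$ into $n=t/(6T)\in\N$ intervals $[t_k,t_{k+1}]$ of length $3T$. Apply Proposition~\ref{quiet} with terminal time $t_k+T$. It gives
\[
P\big(U_{t_k}(w_R(\cdot-x))>\eta_0\big)\le C\eta_0^{-1}X_0\big(w_{(t/2)^\lambda}(\cdot-x)\big).
\]
Fix $x$ so far away that the right side is at most $\varrho$. By \eqref{alive}, we can then fix $I>0$ such that $\inf_{s\le t}X_s(w_1(\cdot-x))\ge I$ with probability at least $1-2\varrho$.

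Call $k$ \emph{good} if $(X_{t_k},Y_{t_k})$, recentred at $x$, satisfies the hypotheses of Proposition~\ref{sep}. By Markov's inequality, at least $n/2$ indices are good with probability at least $1-4\varrho$. Let
\[
\mathcal A=\big\{|X_{t_k}(B(x,2R))-Y_{t_k}(B(x,2R))|<R^b\text{ for all }k\le n\big\}.
\]
Applying Proposition~\ref{sep} conditionally at each good $t_k$, we get
\[
P(\mathcal A)\le4\varrho+(1-c_IT^{1-\delta})^{n/2}\le5\varrho
\]
once $T$ is small. Fix such a $T$. The bound holds for every $\epsilon$.

Now let $\epsilon\to0$. For every real measurable function $G$ of the noise, $G(L')-G(L)\to0$ in probability. This is clear when $G$ depends only on the atoms in a set of finite intensity, and such functions are dense. Apply it to the finitely many functions $F(\cdot)_{t_k}(B(x,2R))$ and to $\pi(L)=P(X=F(L)\text{ on }[0,t]\,|\,L)$. We obtain
\[
\liminf_{\epsilon\to0}P(\mathcal A)\ge\lim_{\epsilon\to0}E\pi(L)\pi(L')=E\pi(L)^2\ge p_0^2=6\varrho,
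\]
which is a contradiction.

Finally, a conditionally independent copy of $X$ can be written as $F(L,\upsilon)$, where $\upsilon$ is uniform and independent of $(X,L)$. The first assertion and Fubini's theorem show that it agrees with $X$ on $[0,t]$ with probability zero.
\end{proof}

The resampling enters the proof of Proposition~\ref{sep} only through the following hypercontractive estimate.

\begin{lemma}\label{hyper}
For each $\epsilon$ there is $q>\frac12$ with the following property. If $M,M'$ are non-negative local martingales with $dM=\int g\,dL$, $dM'=\int g'\,dL'$ and $g,g'\ge0$, then $(MM')^q$ is a supermartingale.
\end{lemma}

\begin{proof}
The product is absorbed at $0$. While it is positive, put $u=g/M$ and $u'=g'/M'$. Take $\frac12<q<\frac{1+\beta}2$. For the common atoms we use
\[
(1+zu)^q(1+zu')^q\le\big(1+z\tfrac{u+u'}2\big)^{2q}.
\]
It follows that the drift of $(MM')^q$ is at most
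\[
(MM')^q(c_{2q}+\epsilon c_q)\int(u^{1+\beta}+u'^{1+\beta})\,dy.
\]
As $q\downarrow\frac12$, we have $c_{2q}+\epsilon c_q\to\epsilon c_{1/2}<0$.
\end{proof}

\subsection{Growth of an isolated cluster}

Fix a smooth, radially non-increasing function $\varphi$ with $1_{B_{1/2}}\le\varphi\le1_{B_1}$, and let $\varphi_r=\varphi(\cdot/r)$. The integral formula for $\Delta_\alpha$ gives
\begin{equation}\label{cut}
\Delta_\alpha\varphi_r\ge c\,r^dw_r-C_0r^{-\alpha}1_{B_r}.
\end{equation}

Let $\eta\in(0,\frac1{10})$ be a constant, to be fixed in Lemma~\ref{growth}. Let $r\ll R$ and $\Delta=\eta r^\alpha$. A \emph{site} is a pair $z=(t_0,x)$ with
\[
t_0\in T+\Delta\N,\qquad t_0+\Delta\le2T,\qquad x\in5r\Z^d\cap B_R.
\]
For small $r$ there are at least $cTR^dr^{-b}$ sites. We now fix a site, and we centre all balls and test functions at $x$. For $t_0\le s\le3T$, define
\[
r_s=R\wedge\big(r^{1/\lambda}+(s-t_0-\Delta)^+\big)^\lambda,\qquad\ell_s=2(10r_s)^b.
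\]
Then $r_{3T}=R$ and $0\le\dot r_s/r_s\le\lambda r_s^{-1/\lambda}$. For small $T$ we also have
\[
\int_{t_0}^{3T}r_s^{-\alpha}ds\le\eta+CT^{1-\lambda\alpha}\le2\eta.
\]

Given a stopping time $\sigma\in[t_0,t_0+\Delta]$, define for $s\ge\sigma$
\begin{align*}
W_s&=X_\sigma(\varphi_r)+\int_\sigma^s\!\!\int\varphi_{r_u}(y)X_u(y)^\gamma L(du,dy)-C_0\int_\sigma^sr_u^{-\alpha}X_u(B_{r_u})\,du,\\
\Gamma_s&=U_s(\Phi_{W_s}).
\end{align*}
By \eqref{cut} and $\partial_s\varphi_{r_s}\ge0$, we have $W_s\le X_s(\varphi_{r_s})$. So $W$ is a lower bound for the mass of the cluster of $X$ near $x$. The quantity $\Gamma$ counts the mass of both solutions within a radius which adapts to $W$. When $W_s\ge\ell_s$, we have $\Phi_{W_s}=1$ on $B_{10r_s}$, and therefore
\begin{equation}\label{order}
W_s\le X_s(\varphi_{r_s})\le U_s(B_{10r_s})\le\Gamma_s.
\end{equation}
Let $\mathcal S$ be the event that $W_s>\ell_s$ and $\Gamma_s<\frac{11}{10}W_s$ for all $s\in[\sigma,3T]$.

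\begin{lemma}\label{growth}
There are $\eta,T_*>0$, depending only on $(\alpha,\beta,\gamma,d)$, such that for $T\le T_*$, on the event
\begin{equation}\label{seed}
W_\sigma\ge\eta^{-2}\ell_\sigma,\qquad\Gamma_\sigma\le(1+\eta)W_\sigma,
\end{equation}
we have $E(W_{3T};\mathcal S\,|\,\cF_\sigma)\ge W_\sigma/2$.
\end{lemma}

\begin{proof}
All expectations are conditional on $\cF_\sigma$. Let $\rho$ be the first time that one of the inequalities defining $\mathcal S$ fails, or $3T$ if neither does. Since $W$ has no negative jumps, $W_\rho\ge\ell_\rho$. So \eqref{order} holds on $[\sigma,\rho]$. Before $\rho$ we have $X_s(B_{r_s})\le2W_s$. Hence $W$ is a supermartingale there, with drift at least $-2C_0r_s^{-\alpha}W_s$, and
\begin{equation}\label{EW}
EW_{s\wedge\rho}\le W_\sigma,\qquad EW_\rho\ge(1-C\eta)W_\sigma.
\end{equation}

\emph{Step 1: the cluster stays isolated.} The map $m\mapsto\Phi_m$ is smooth with values in $C_b^2$, so It\^o's formula applies to $\Gamma$. Consider an atom of the noise at $y$, which adds mass $j$ to $U$ at $y$ and increases $W$ by $j'\ge0$. If $j'>0$, then $y\in B_{r_s}$ and $\Phi_{W+j'}(y)=\Phi_W(y)=1$. In every case, therefore, the jump of $\Gamma$ is
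\[
j\Phi_W(y)+U(\Phi_{W+j'}-\Phi_W).
\]
By concavity of $m\mapsto\Phi_m(y')$ for each $y'$, this is at most its linear part $j\Phi_W(y)+j'U(\partial_m\Phi_W)$. So the jumps make a non-positive contribution to the drift of $\Gamma$. So does the drift of $W$, because $\partial_m\Phi_m\ge0$. By \eqref{w}, the drift of $\Gamma$ is then at most
\[
U(\Delta_\alpha\Phi_W)\le CW^{-\alpha/b}\Gamma\le Cr_s^{-\alpha}W.
\]
Together with \eqref{seed} and \eqref{EW}, this gives $E(\Gamma_\rho-W_\rho)\le C\eta W_\sigma$. Since $\Gamma_\rho\ge W_\rho$,
\begin{equation}\label{loss1}
E\big(W_\rho;\Gamma_\rho\ge\tfrac{11}{10}W_\rho\big)\le C\eta W_\sigma.
\end{equation}

\emph{Step 2: little mass is lost at the lower barrier.} Before $\rho$, we have $X_s(\varphi_{r_s})\ge W_s\ge\frac12X_s(B_{r_s})$. Jensen's inequality gives $X_s(\varphi_{r_s}^{1/\gamma})\ge cW_s$. By H\"older's inequality, the clock of $W$ grows at rate
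\[
\int\big(\varphi_{r_s}^{1/\gamma}X_s\big)^\kappa dy\ge c\,r_s^{-d(\kappa-1)}W_s^\kappa.
\]
Let $G=\sqrt{\ell W}$ and $v=W/\ell$. The drift of $G$ is at most
\[
G\big(C\dot r_s/r_s-c\,r_s^{-\chi}v^{-\omega}\big).
\]
This is non-positive unless $v^\omega\ge c\,r_s^{1/\lambda-\chi}$. In that case $G=Wv^{-1/2}\le CWr_s^{\epsilon_1}$, where $\epsilon_1=(\chi-1/\lambda)/(2\omega)>0$. Hence the drift of $G$ is always at most $CW_sr_s^{\epsilon_1-1}\dot r_s$. By \eqref{seed} and \eqref{EW},
\begin{equation}\label{loss2}
E(W_\rho;W_\rho=\ell_\rho)\le EG_\rho\le(\eta+CR^{\epsilon_1})W_\sigma.
\end{equation}

Subtracting \eqref{loss1} and \eqref{loss2} from \eqref{EW} gives $E(W_{3T};\mathcal S)\ge(1-C\eta-CR^{\epsilon_1})W_\sigma$. We choose $\eta$ small, and then $T_*$.
\end{proof}

\subsection{Birth of a cluster in one solution only}

From now on $\eta$ is fixed. Still centring at $x$, let $\psi=(1-\varphi_{r/2})w_r$ and
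\[
J_s=U_s(w_r),\qquad\nu_s=U_s(\psi).
\]
The function $\psi$ vanishes on $B_{r/4}$ and equals $w_r$ outside $B_{r/2}$.

\begin{lemma}\label{birth}
There are $\eta_0,c>0$ such that the following holds under the hypotheses of Proposition~\ref{sep}, if $T_I$ is small. For all sufficiently small $r$ (depending on $\epsilon$, $I$ and $T$) and every site $z$, there are a stopping time $\sigma\in[t_0,t_0+\Delta]$ and an event $\mathcal B\in\cF_\sigma$ such that
\[
E(W_\sigma;\mathcal B)\ge cIr^b.
\]
On $\mathcal B$, \eqref{seed} holds, $J_{t_0}<1$, and $\nu_s<1$ for all $s\in[t_0,\sigma]$.
\end{lemma}

\begin{proof}
Set
\[
m_s=r^{-b}X_s(\varphi_{r/4}),\qquad m'_s=r^{-b}Y_s(B_{r/2}),\qquad n_s=r^{-b}U_s(B_{2r}).
\]
Outside $B_{r/2}$ we have $\Phi_W\le W|y|^{-b}\le C_1W\psi$. Whatever $\sigma$ is, it follows that
\begin{equation}\label{atbirth}
W_\sigma\ge r^bm_\sigma,\qquad\Gamma_\sigma\le W_\sigma+r^bm'_\sigma+C_1W_\sigma\nu_\sigma.
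\end{equation}
We may take $C_1\ge1$. Let $\eta_1=\eta/(2C_1)$. For a large constant $K$, let $\sigma$ be the first time after $t_0$ at which $J\ge K$ or $\nu\ge\eta_1$, or $t_0+\Delta$ if that is earlier.

\emph{Step 1: a typical event.} By \eqref{w}, the drifts of $J$ and $\nu$ are bounded in absolute value by $Cr^{-\alpha}J$. In particular,
\begin{equation}\label{maxJ}
P\Big(\sup_{[t_0,t_0+\Delta]}J\ge u\,\Big|\,\cF_{t_0}\Big)\le CJ_{t_0}/u.
\end{equation}
Let $\mathcal Q=\{J_{t_0}\le\eta_2\}$. Here $\eta_2<\eta_1$ is chosen so that, on $\mathcal Q$, the bound \eqref{maxJ} with $u=\eta_1/2$ is at most $\frac1{10}$.

Apply Proposition~\ref{quiet} to $X$ and to $Y$, with terminal time $t_0+r^{1/\lambda}\ge T$. Since $|x|\le R$, it gives $P(\mathcal Q^c)\le C\eta_0/\eta_2$. We fix $\eta_0$ so that this is at most $\frac1{10}$.

Apply Lemma~\ref{drop} with $\phi=w_1$ on $[0,3T)$. For small $T_I$ it shows that, with probability at least $\frac9{10}$, $X_s(w_r)\ge X_s(w_1)\ge cI$ for all $s<3T$. Hence, with probability at least $\frac12$,
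\begin{equation}\label{typical}
\mathcal Q\text{ occurs},\quad\sigma=t_0+\Delta,\quad\text{and}\quad\nu_s\le\eta_1/2,\ \ X_s(w_r)\ge cI\ \text{ on }[t_0,\sigma].
\end{equation}

\emph{Step 2: nearby mass is usually negligible.} Before $\sigma$, by \eqref{rate}, the drift of $\sqrt{1+X_s(w_r)}$ is at most
\[
CKr^{-\alpha}-c_Kr^{-\chi}\big(r^{-b}X_s(B_{2r})\big)^\kappa.
\]
The same holds for $Y$. Therefore $E(\int_{t_0}^\sigma r^{-\alpha}n_s^\kappa\,ds;\mathcal Q)\le C_Kr^{\chi-\alpha}$. Since $\Delta r^{-\alpha}\le1$, H\"older's inequality gives
\begin{equation}\label{occ}
E\Big(\int_{t_0}^\sigma r^{-\alpha}n_s\,ds;\mathcal Q\Big)\le C_Kr^{(\chi-\alpha)/\kappa}.
\end{equation}

\emph{Step 3: the incoming mass forms large clusters.} Let $g(u)=((1-u/\eta_1)^+)^3$ and
\[
\Psi_s=\Big(1-\frac{s-t_0}\Delta\Big)m_s\,g(\nu_s).
\]
The processes $m$ and $\nu$ have no common jumps, because $\varphi_{r/4}\psi=0$. The function $g$ is convex, and $m\le n$. Using \eqref{cut}, we find that before $\sigma$ the drift of $\Psi$ is at least
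\[
c\,r^{-\alpha}\Big(1-\frac{s-t_0}\Delta\Big)g(\nu_s)X_s(w_r)-C_Kr^{-\alpha}n_s.
\]
By \eqref{typical} and \eqref{occ},
\[
E(\Psi_\sigma;\mathcal Q)\ge c_2I-C_Kr^{(\chi-\alpha)/\kappa},
\]
where $c_2>0$ does not depend on $K$ or $\epsilon$. Let $\mathcal B'=\mathcal Q\cap\{\Psi_\sigma>0\}$. On $\mathcal B'$ we have $\sigma<t_0+\Delta$ and $\nu<\eta_1$ on $[t_0,\sigma]$. Hence $J_\sigma\ge K$ there. As $\Psi\le m$, the same lower bound holds for $E(m_\sigma;\mathcal B')$.

\emph{Step 4: $Y$ misses the cluster.} Define
\[
\mathcal B=\mathcal B'\cap\big\{m_\sigma\ge\sqrt K,\ m'_\sigma\le\tfrac\eta2m_\sigma\big\}.
\]
By \eqref{maxJ}, $E(m_\sigma;\mathcal B',m_\sigma<\sqrt K)\le CK^{-1/2}$.

For $s\in[t_0,t_0+\Delta]$, let $M_s=r^{-\alpha}S_{t_0+2r^\alpha-s}X_s(x)$, and define $M'$ from $Y$ in the same way. By \eqref{heat}, $M_s\asymp X_s(w_r)$ and $M'_s\asymp Y_s(w_r)$. So $m\le CM$ and $m'\le CM'$, and the initial values are bounded on $\mathcal Q$. Lemma~\ref{hyper} gives $E((m_\sigma m'_\sigma)^q;\mathcal Q)\le C$. Consequently,
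\[
E\big(m_\sigma;\mathcal Q,\ m_\sigma\ge\sqrt K,\ m'_\sigma>\tfrac\eta2m_\sigma\big)\le CK^{(1-2q)/2}.
\]
Choose $K$ large, depending on $\epsilon$ and $I$, and then $r$ small. We obtain $E(m_\sigma;\mathcal B)\ge c_2I/2$. For large $K$, \eqref{atbirth} shows that \eqref{seed} holds on $\mathcal B$, and it gives the stated bound for $W_\sigma$.
\end{proof}

\subsection{Proof of Proposition~\ref{sep}}

For each site $z$, let $E_z=\mathcal B\cap\mathcal S$. By Lemmas~\ref{growth} and \ref{birth},
\begin{equation}\label{persite}
E(W_{3T};E_z)\ge cIr^b.
\end{equation}

We claim that the events $E_z$ are disjoint. Suppose that $E_z$ and $E_{z'}$ both occur, where $z\ne z'=(t_0',x')$ and $t_0\le t_0'$. Primes now refer to the site $z'$. We have $r'_s\le r_s$. For $s\ge t_0+\Delta$ we also have
\begin{equation}\label{big}
X_s(B(x,r_s))\ge W_s\ge2(10r_s)^b.
\end{equation}
Suppose first that $t_0<t_0'$ and $|x-x'|\le5r_{t_0'}$. Then \eqref{big} at time $t_0'$ and \eqref{w} give $J'_{t_0'}>1$, which contradicts Lemma~\ref{birth}.

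In all other cases there is a time $s\in[(t_0+\Delta)\vee t_0',3T]$ with $|x-x'|=5r_s$. This is because distinct grid points are at least $5r$ apart, while $|x-x'|\le2R<5r_{3T}$. If $s\le\sigma'$, then \eqref{big} gives $\nu'_s>1$, which is again a contradiction.

If $s>\sigma'$, the balls $B(x,r_s)$ and $B(x',r'_s)$ are disjoint and lie in $B(x,10r_s)$. So $W_s+W'_s\le\Gamma_s<\frac{11}{10}W_s$, that is, $W_s>10W'_s$. But then \eqref{big} gives
\[
\Gamma'_s\ge W'_s+\tfrac12W_s\big(1\wedge W'_s(6r_s)^{-b}\big)\ge2W'_s,
\]
which is impossible on $E_{z'}$. This proves the claim.

We return to balls centred at the origin. Let $D=X_{3T}(B_{2R})-Y_{3T}(B_{2R})$. Since $B(x,R)\subset B_{2R}\subset B(x,10R)$, \eqref{order} shows that on $E_z$,
\[
X_{3T}(B_{2R})\ge W_{3T},\qquad Y_{3T}(B_{2R})\le\Gamma_{3T}-W_{3T}\le\tfrac1{10}W_{3T}.
\]
Thus $D\ge\frac9{10}W_{3T}\ge R^b$ on $E_z$. Summing \eqref{persite} over the sites gives
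\[
E(D;D\ge R^b)\ge cITR^d.
\]
Neither $r$ nor $\epsilon$ appears in this bound.

Finally, $EX_{3T}(B_{2R})\le CR^bX_0(w_R)\le CR^b$, and $R^b\le T^a$ because $\lambda b>a$. With $q=1+\beta/2$, \eqref{moment} gives
\[
EX_{3T}(B_{2R})^q\le CR^bT^{a(q-1)}.
\]
By H\"older's inequality and \eqref{delta},
\[
P(D\ge R^b)\ge\frac{(cITR^d)^{q/(q-1)}}{(CR^bT^{a(q-1)})^{1/(q-1)}}=c_I\,T^{1-a}R^d\Big(\frac T{R^\alpha}\Big)^{2/\beta}=c_IT^{1-\delta}.
\]
This proves Proposition~\ref{sep}, and with it Theorem~\ref{below}(b). \qed

\medskip
Theorem~\ref{main} now follows by taking $\gamma=\frac1{1+\beta}$. If $\beta\le\beta^*$, then (ii), (iii) and (iv) hold by Proposition~\ref{exist} and Theorem~\ref{above}. If $\beta>\beta^*$, then all three fail by Theorem~\ref{below}, since $P(\zeta>t)>0$.

\end{document}
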